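# The weak Pinsker property fails for every non-amenable sofic group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a countable non-amenable sofic group and let $0<h<\infty$. We construct a free mixing action of $\Gamma$ that has no nontrivial direct Bernoulli factor, although for every sofic approximation it has entropy $h$ and completely positive entropy. Together with Austin's theorem, this shows that the weak Pinsker property characterizes amenability among sofic groups. The action is an inverse limit of Bernoulli shifts, and its reduced sofic homology vanishes in every dimension. This answers two questions of Bowen. For Rokhlin entropy, the construction works for every non-amenable group that has a free ergodic action of finite positive entropy.

## 1. Introduction

Throughout, $\Gamma$ is a countably infinite group. Actions are measure-preserving actions on standard probability spaces, and null sets are ignored. We write $h_\Sigma$ for sofic entropy along a sofic approximation $\Sigma$, and $\operatorname{Rok}$ for Rokhlin entropy.

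A Bernoulli shift $B$ is a *direct factor* of $X$ if $X\cong B\times Y$ for some action $Y$. The action $X$ has the *weak Pinsker property* (WPP) with respect to $\Sigma$ if for every $\varepsilon>0$ there is such a splitting with $h_\Sigma(Y)<\varepsilon$. The *Rokhlin WPP* is defined in the same way, with $\operatorname{Rok}(Y)<\varepsilon$.

### Previous results

- Austin [A1] proved that every free ergodic action of an amenable group has the WPP.
- Bowen [B1, Theorem 1.1] proved that a free group of sufficiently large rank has a sofic approximation $\Sigma$ and a free ergodic action without the WPP with respect to $\Sigma$.
- Austin, Bowen and Shriver [ABS] obtained the strongest previous result known to me. For the free product of $d$ copies of $\mathbb Z/k\mathbb Z$, where $k>d\ge3$, they constructed an action with no nontrivial direct Bernoulli factor. Along typical random sofic approximations, it has entropy $(1-d/k)\log 2$ and completely positive entropy.

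Both counterexamples rely on the shattering of model spaces over random sofic approximations. Bowen asked whether the WPP fails for every non-amenable sofic group, and whether vanishing of the $0$-dimensional sofic homology implies the WPP [B1, §9, Questions 8 and 9].

### New results

Let $\operatorname{Rok}_{\sup}(\Gamma)$ be the supremum of the finite Rokhlin entropies of free ergodic actions of $\Gamma$. It is infinite when $\Gamma$ is sofic; see [S2].

**Theorem A.** *Let $\Gamma$ be non-amenable, and let $h$ be a real number with $0<h\le \operatorname{Rok}_{\sup}(\Gamma)$. There is a free mixing action $X$ of $\Gamma$ with the following properties.*

1. *$X$ is an inverse limit of Bernoulli shifts with finite base spaces.*
2. *$\operatorname{Rok}(X)=h$, and every nontrivial factor of $X$ has positive Rokhlin entropy.*
3. *$X$ has no nontrivial direct Bernoulli factor.*

*If $\Gamma$ is sofic, then every $h\in(0,\infty)$ is allowed, and the same action satisfies the following for every sofic approximation $\Sigma$.*

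4. *$h_\Sigma(X)=h$, and every nontrivial factor of $X$ has positive $\Sigma$-entropy.*
5. *The reduced sofic homology of $X$ with respect to $\Sigma$ vanishes in every dimension.*

Thus the answer to Bowen's Question 8 is yes, and the answer to Question 9 is no. The group need not contain a free subgroup, the entropy can be prescribed, and one action works for all sofic approximations.

**Corollary B.**

1. *Let $\Sigma$ be any sofic approximation to $\Gamma$. Every free ergodic action of $\Gamma$ has the WPP with respect to $\Sigma$ if and only if $\Gamma$ is amenable.*
2. *An arbitrary countably infinite group $\Gamma$ has a free ergodic action of finite Rokhlin entropy without the Rokhlin WPP if and only if $\Gamma$ is non-amenable and $\operatorname{Rok}_{\sup}(\Gamma)>0$.*

*Proof.* The counterexamples come from Theorem A. If $\operatorname{Rok}_{\sup}(\Gamma)=0$, every action considered in (2) has entropy zero, so it has the Rokhlin WPP trivially.

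If $\Gamma$ is amenable, [A1] gives splittings $B\times Y$ in which $Y$ has arbitrarily small Kolmogorov–Sinai entropy. We can make $Y$ free by moving into it a direct Bernoulli factor of $B$ of small entropy [OW]. The three entropies of $Y$ then agree [KL], [AS, Corollary 1.9]. ∎

### Method

The action is generated by an i.i.d. process $b$ of entropy $h$ and by processes $y_1,y_2,\dots$ of rapidly decreasing entropy. The process $y_j$ records sparse hash values of $y_{j+1}$ and of part of $b$. The seeds for these hashes are themselves part of $b$.

Suppose that we resample a small fraction of the coordinates of a direct Bernoulli factor. Then $y_1$ changes little. Because $b$ carries the full entropy of the action, the seeds are nearly independent of any sparse pattern of changes, so the hashes detect such patterns. It follows that $y_2$ changes much less than $y_1$, that $y_3$ changes less again, and finally that $b$ does not change at all. This leaves no entropy for the direct factor.

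Several ingredients have precedents. Inverse limits along entropy-increasing factor maps appear in [B3]. Parity checks obstruct direct Bernoulli factors in [ABS], and resampling is used in [A2, B1]. Combining a deformation with spectral gap is an idea of Popa [P]. The hash is the standard polynomial example of universal hashing, a notion from [CW], and the cascade of ever smaller checks resembles Spielman's codes [Sp]. Deducing complete positivity from (F3) below follows Seward [S2].

## 2. Preliminaries

An *observable* on an action $W$ is a measurable function with countable range. It is *finite* if its range is finite. For an observable $f$ and $T\subset\Gamma$, put
$$f^T=(f\circ g^{-1})_{g\in T}.$$
Let $\langle f\rangle$ be the invariant $\sigma$-algebra generated by $f$. We call $f$ *i.i.d.* if its translates are independent.

We use natural logarithms. We write $H$ for Shannon entropy, $H_2$ for the binary entropy function, and $I(f;\mathcal G)=H(f)-H(f\mid\mathcal G)$ for mutual information.

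For invariant $\sigma$-algebras $\mathcal A,\mathcal F$ of an ergodic action $W$, define
$$\operatorname{Rok}_W(\mathcal A\mid\mathcal F)=\inf\{H(\alpha\mid\mathcal F):\ \alpha\text{ an observable on }W,\ \mathcal A\subset\langle\alpha\rangle\vee\mathcal F\}.$$
When $\mathcal A$ is the full $\sigma$-algebra we write $\operatorname{Rok}(W\mid\mathcal F)$. When also $\mathcal F$ is trivial, this is $\operatorname{Rok}(W)$.

We use the following published results. In all of them $W$ is free and ergodic, and the $\sigma$-algebras are invariant.

- **(F1)** $\operatorname{Rok}_W(\mathcal A\vee\mathcal A'\mid\mathcal F)\le \operatorname{Rok}_W(\mathcal A\mid\mathcal F)+\operatorname{Rok}_W(\mathcal A'\mid\mathcal A\vee\mathcal F)$. [S2, Corollary 2.5]
- **(F2)** If $L^\Gamma$ is a Bernoulli shift with $\sigma$-algebra $\mathcal L$, then $\operatorname{Rok}(W\times L^\Gamma\mid\mathcal L)=\operatorname{Rok}(W)$. [S3, Corollary 1.3]
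- **(F3)** If $\langle\alpha\rangle\vee\mathcal F$ is the full $\sigma$-algebra, then $\operatorname{Rok}(W\mid\mathcal F)\le |T|^{-1}H(\alpha^T\mid\mathcal F)$ for every finite nonempty $T\subset\Gamma$. [S3, Theorem 1.5]
- **(F4)** A Bernoulli shift with finite base entropy $c$ has Rokhlin entropy $\min(c,\operatorname{Rok}_{\sup}(\Gamma))$. [S2, Theorem 1.10]
- **(F5)** If $\operatorname{Rok}(W\mid\mathcal F)<c$, there is a finite observable $\alpha$ with $H(\alpha)<c$ such that $\langle\alpha\rangle\vee\mathcal F$ is the full $\sigma$-algebra. [S1]; see [AS, Theorem 1.1].
- **(F6)** If $\Gamma$ is non-amenable, all nontrivial Bernoulli shifts over $\Gamma$ factor onto each other. [B4, Corollary 1.3]
- **(F7)** $h_\Sigma(W)\le\operatorname{Rok}(W)$ for every sofic approximation $\Sigma$. [B2]; see [AS, Proposition 1.10].

From now on $\Gamma$ and $h$ are as in Theorem A.

**Lemma 2.1.** *There is a positive integer $C$ with the following property. For each $\delta=2^{-n}$ with $n\ge1$, there is a set $S(\delta)\subset\Gamma$ of size at most $\delta^{-C}$ such that*
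$$\mathbb P(A)=\delta\quad\Longrightarrow\quad \mathbb P(S(\delta)A)\ge1-\delta$$
*for every measurable set $A$ in every inverse limit of Bernoulli shifts.*

*Proof.* By Kesten's criterion [K], some finitely supported probability measure $\omega$ on $\Gamma$ has norm less than $1$ in the regular representation. Passing to a convolution power, we may assume this norm is at most $1/2$. Let $D$ be the support of $\omega$, choose $C$ with $|D|\le2^C$, and set $S(2^{-n})=D^n$.

Let $Pf=\sum_g\omega(g)f\circ g^{-1}$. For a Bernoulli shift, $\Gamma$ permutes the nonconstant elements of the usual product orthonormal basis, with finite stabilizers. So the representation on mean-zero functions embeds in a multiple of the regular representation, and $P$ has norm at most $1/2$ on those functions. By density, this bound passes to inverse limits.

The function $P^n1_A$ vanishes outside $D^nA$. Hence
$$\bigl(1-\mathbb P(D^nA)\bigr)\delta^2\le\|P^n(1_A-\delta)\|_2^2\le4^{-n}\delta=\delta^3.\qquad∎$$

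The next lemma says that an i.i.d. process carrying all the entropy is nearly independent of any process of small entropy.

**Lemma 2.2.** *Let $W$ be free and ergodic. Let $b=(p,r)$ be an i.i.d. observable with $H(b)=h$, where $p$ and $r$ are independent. Let $\mathcal F$ be an invariant $\sigma$-algebra such that*
$$\operatorname{Rok}(W\mid\mathcal F)=h,\qquad \operatorname{Rok}(W\mid\mathcal F\vee\langle b\rangle)=0.$$
*Then for every finite observable $\zeta$ and every finite nonempty $T\subset\Gamma$,*
$$I\bigl(p^T;\ \mathcal F\vee\langle r,\zeta\rangle\bigr)\le |T|\,H(\zeta).$$

*Proof.* Put $\mathcal G=\mathcal F\vee\langle r,\zeta\rangle$. The factor given by $\mathcal G\vee\langle p\rangle$ extends the nontrivial Bernoulli shift $\langle b\rangle$, so it is free. Applying (F3) to this factor gives
$$\operatorname{Rok}_W(\langle p\rangle\mid\mathcal G)\le |T|^{-1}H(p^T\mid\mathcal G)=H(p)-|T|^{-1}I(p^T;\mathcal G).$$
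Also $\operatorname{Rok}(W\mid\mathcal G\vee\langle p\rangle)=0$. By (F1),
$$h\le H(r)+H(\zeta)+H(p)-|T|^{-1}I(p^T;\mathcal G).$$
Since $H(p)+H(r)=h<\infty$, the lemma follows. ∎

## 3. The construction

### Parameters

Let $\theta\le1/32$ be a power of $1/2$, to be fixed below. For $j\ge1$ put
$$\theta_j=\theta^{2^{j-1}},\qquad \delta_j=\theta_j/8,\qquad q_j=\theta_j^{-(3C+1)},\qquad S_j=S(\delta_{j+1}).$$
Each $q_j$ is a power of $2$, and $q_{j+1}=q_j^2$. Let $\mathbb F_j$ be the field with $q_j$ elements. Since $\delta_{j+1}=\theta_j^2/8\ge\theta_j^3$, we have
$$6|S_j|\le6\theta_j^{-3C}\le q_j/4.\tag{3.1}$$

Enumerate the $6|S_j|$ coordinates of $(\mathbb F_j^6)^{S_j}$. For $v$ in this space and $x\in\mathbb F_j$, define
$$\varphi_j(x,v)=\sum_{i=1}^{6|S_j|}v_ix^i.$$
For an extra symbol $*$, put $\varphi_j(*,v)=0$. The function $\varphi_j$ is linear in $v$. Counting roots and using (3.1), we get
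$$\bigl|\{x\in\mathbb F_j:c+\varphi_j(x,v)\ne0\}\bigr|\ge\tfrac34q_j\qquad\text{for all }v\ne0,\ c\in\mathbb F_j.\tag{3.2}$$

For $j\ge1$ we use variables with the following laws.

- $s_j$ equals $*$ with probability $1-\theta_j$, and is otherwise uniform in $\mathbb F_j$.
- $y_j$ equals $*$ with probability $1-\theta_j$, and is otherwise uniform in $\mathbb F_j^2$.
- $p_j\in\{0,1\}$ equals $1$ with probability $\theta_j^2$.
- $b_j=(s_j,p_j)$, with independent coordinates.

Both $H(b_j)$ and $H(y_j)$ are $O(\theta_j\log(1/\theta_j))$, with constants depending only on $C$. In particular $\sum_jH(y_j)<\infty$. Fix $\theta$ so small that $\sum_{j\ge1}H(b_j)<h$ and, for every $j$,
$$H_2(\delta_{j+1})+6\delta_{j+1}\log q_j+2H(p_j)<\theta_j/8.\tag{3.3}$$
This is possible because the left side of (3.3) is $O(\theta_j^2\log(1/\theta_j))$. Finally, choose a finitely supported law for $b_0$ such that
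$$\sum_{j\ge0}H(b_j)=h.$$

For $j\ge1$, let $X_j$ be the Bernoulli shift generated by an i.i.d. observable
$$\xi_j=(b_0,\dots,b_{j-1},y_j)$$
whose coordinates are independent and have the laws above.

### The factor maps

Fix finite sets $\Lambda_1\subset\Lambda_2\subset\cdots$ with union $\Gamma$. We recursively define factor maps $X_{j+1}\to X_j$ and integers $n_0<n_1<\cdots$ with $n_k>k$. The variable $b_k$ will be hashed at all levels $j\ge n_k$. Steps (a)–(c) below delay this hashing long enough to give completely positive entropy.

Choose $n_0\ge1$ such that $b_0$ takes at most $q_{n_0}$ values. Suppose that $n_0,\dots,n_{j-1}$ and the maps $X_j\to\cdots\to X_1$ have been defined. Then $\xi_1,\dots,\xi_j$ are observables on $X_j$.

**(a)** Choose a finite set $E_j\subset\Gamma$ such that $(\xi_1,\dots,\xi_j)^{\Lambda_j}$ agrees with a function of $\xi_j^{E_j}$ with probability at least $1-1/j$.

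**(b)** By (F6), there is a $\langle p_j\rangle$-measurable i.i.d. observable $\psi_j$ on $X_{j+1}$ that is uniform in $\mathbb F_j$. Choose a finite nonempty set $T_j\subset\Gamma$ such that $\psi_j^{E_j}$ agrees with a function of $p_j^{T_j}$ with probability at least $1-1/j$.

**(c)** Choose $n_j>\max(j,n_{j-1})$ so large that $(b_0,\dots,b_j)$ takes at most $q_{n_j}$ values and
$$|T_j|\,H(y_{n_j})\le j^{-2}.\tag{3.4}$$

**(d)** Let $J_j=\{k:n_k\le j\}$. This is a possibly empty initial segment of $\{0,\dots,j-1\}$. The tuple $(b_k)_{k\in J_j}$ takes at most $q_j$ values, and $y_{j+1}$ takes $q_j^4+1\le q_j^5$ values. So we may fix an injective encoding
$$M_j\in\mathbb F_j^6\quad\text{of}\quad\bigl(y_{j+1},(b_k)_{k\in J_j}\bigr).$$
Define observables on $X_{j+1}$ by
$$u_j=\psi_j+\varphi_j\bigl(s_j,M_j^{S_j}\bigr),\qquad
y_j=\begin{cases}(s_j,u_j)&\text{if }s_j\ne *,\\ *&\text{if }s_j=*.\end{cases}\tag{3.5}$$

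The observable $u_j-\psi_j$ is measurable with respect to $\langle b_0,\dots,b_{j-1},s_j,y_{j+1}\rangle$. The process $\psi_j^\Gamma$ is independent of this $\sigma$-algebra and has the Haar distribution on $\mathbb F_j^\Gamma$. Hence $u_j^\Gamma$ is also Haar distributed and independent of this $\sigma$-algebra.

It follows that $(b_0,\dots,b_{j-1},y_j)$ is i.i.d. with the law of $\xi_j$. This defines the factor map $X_{j+1}\to X_j$ and completes the recursion.

### The action

Let $X=\varprojlim X_j$. It is free and mixing because each $X_j$ is. This gives Theorem A(1).

We regard all the variables above as observables on $X$. The sequence $b=(b_0,b_1,\dots)$ has independent coordinates with summable entropies, so it is countably valued almost surely. It is an i.i.d. observable with $H(b)=h$.

Step (a) gives the following approximation property:
$$\text{for each measurable }A\subset X\text{ there are }A_j\in\sigma(\xi_j^{E_j})\text{ with }\mathbb P(A\triangle A_j)\to0.\tag{3.6}$$

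## 4. Rokhlin entropy

**Lemma 4.1.** *$\operatorname{Rok}(X\mid\langle b\rangle)=0$ and $\operatorname{Rok}(X)=h$.*

*Proof.* For every $j$, the observables $b$ and $(y_i)_{i\ge j}$ together generate $X$. The entropy of the latter is at most $\sum_{i\ge j}H(y_i)$, which tends to $0$. This proves the first assertion and the bound $\operatorname{Rok}(X)\le h$.

Now let $\alpha$ be a generating observable of finite entropy. Fix $k$ and $\varepsilon>0$, and put $a=(b_0,\dots,b_k)$. There is a finite set $T$ with $H(a\mid\alpha^T)<\varepsilon$.

Finite observables on the factors $X_m$ are dense among finite-entropy observables for the metric $H(\alpha\mid\alpha')+H(\alpha'\mid\alpha)$. So there are $m>k$ and an observable $\alpha'$ on $X_m$ with
$$H(\alpha')<H(\alpha)+\varepsilon,\qquad H(a\mid(\alpha')^T)<\varepsilon.$$

The action $X_m$ is the product of the Bernoulli shift $\langle a\rangle$ and another Bernoulli shift, whose $\sigma$-algebra we call $\mathcal L$. Since $H(a)\le h\le\operatorname{Rok}_{\sup}(\Gamma)$, facts (F4), (F2) and (F1) give
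$$H(a)=\operatorname{Rok}(X_m\mid\mathcal L)\le H(\alpha')+H(a\mid\langle\alpha'\rangle)<H(\alpha)+2\varepsilon.$$
Letting $\varepsilon\to0$ and $k\to\infty$ gives $H(\alpha)\ge h$. ∎

**Proposition 4.2.** *Every nontrivial invariant $\sigma$-algebra $\mathcal F$ of $X$ satisfies $\operatorname{Rok}(X\mid\mathcal F)<h$.*

*Proof.* Suppose that $\operatorname{Rok}(X\mid\mathcal F)=h$. We show that $\mathcal F$ is trivial.

By Lemma 4.1, Lemma 2.2 applies to $X$, $b$ and $\mathcal F$. First take $p=(b_0,\dots,b_k)$ and $\zeta$ constant. Since $k$ and $T$ are arbitrary, we conclude that
$$\mathcal F\text{ is independent of }\langle b\rangle.\tag{4.1}$$

Next fix $A\in\mathcal F$ and $j\ge1$. Let $r$ be $b$ with the coordinate $p_j$ deleted, and put
$$\mathcal G=\mathcal F\vee\langle r,y_{n_j}\rangle.$$
For $i<n_j$ we have $J_i\subset\{0,\dots,j-1\}$. So (3.5) and downward induction show that $y_{n_j},y_{n_j-1},\dots,y_{j+1}$ are $\mathcal G$-measurable. Hence $M_j$ and $u_j-\psi_j$ are $\mathcal G$-measurable too. Define
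$$a=(b_0,\dots,b_{j-1},s_j)^{E_j},\qquad v=(u_j-\psi_j)^{E_j},\qquad U=(1_A,a,v).$$
Then $U$ is $\mathcal G$-measurable. Lemma 2.2 and (3.4) give
$$I(p_j^{T_j};U)\le j^{-2}.$$

By Pinsker's inequality, the law of $(p_j^{T_j},U)$ is within total variation distance $1/j$ of the product of its marginals. Now apply the approximation in step (b), once in the joint law and once in the product law. We find that the law of $(\psi_j^{E_j},U)$ is within $3/j$ of the product of the uniform law on $\mathbb F_j^{E_j}$ and the law of $U$.

Let $A_j\in\sigma(\xi_j^{E_j})$. Its indicator has the form
$$\chi(a,u_j^{E_j})=\chi(a,\psi_j^{E_j}+v)$$
for a $\{0,1\}$-valued function $\chi$. Let $\bar\chi(a)$ be the uniform average of $\chi(a,\cdot)$. The uniform law is translation invariant, so
$$\bigl|\mathbb P(A\cap A_j)-\mathbb E[1_A\bar\chi(a)]\bigr|\le3/j.$$
By (4.1), $A$ is independent of $a$. Also $\mathbb E\bar\chi(a)=\mathbb P(A_j)$, because $u_j^{E_j}$ is uniform and independent of $a$. Therefore
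$$|\mathbb P(A\cap A_j)-\mathbb P(A)\mathbb P(A_j)|\le3/j.$$
Choose $A_j\to A$ as in (3.6). In the limit, $\mathbb P(A)=\mathbb P(A)^2$. Thus $\mathcal F$ is trivial. ∎

If $Y$ is a nontrivial factor of $X$ with $\sigma$-algebra $\mathcal F$, then (F1) gives
$$\operatorname{Rok}(Y)\ge h-\operatorname{Rok}(X\mid\mathcal F)>0.$$
This completes the proof of Theorem A(2).

## 5. Direct Bernoulli factors

**Proposition 5.1.** *In every decomposition $X\cong K^\Gamma\times Y$ with $K^\Gamma$ a Bernoulli shift, the observable $b$ is measurable with respect to $Y$.*

*Proof.* Identify $X$ with $K^\Gamma\times Y$.

**Step 1: resampling.** Let
$$W=X\times K^\Gamma\times[0,1]^\Gamma,$$
where $[0,1]$ carries Lebesgue measure. Write points of $W$ as $(\beta,y,\beta',\tau)$. For $t\in[0,1]$, let $\beta^t(g)$ equal $\beta'(g)$ if $\tau(g)<t$, and $\beta(g)$ otherwise. Then
$$\pi_t(\beta,y,\beta',\tau)=(\beta^t,y)$$
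defines a factor map $\pi_t:W\to X$. The map $\pi_0$ is the projection, and we use it to regard observables on $X$ as observables on $W$.

The action $W$ is an inverse limit of Bernoulli shifts, so Lemma 2.1 applies to it. Let $\mathcal L$ be the $\sigma$-algebra generated by $(\beta',\tau)$. By (F2) and Lemma 4.1,
$$\operatorname{Rok}(W\mid\mathcal L)=h,\qquad\operatorname{Rok}(W\mid\mathcal L\vee\langle b\rangle)=0.$$
Lemma 2.2, with $p=s_j$ and $T=\{e\}$, therefore gives
$$I(s_j;\langle\zeta\rangle)\le H(\zeta)\quad\text{for every finite observable }\zeta\text{ on }W.\tag{5.1}$$

For a finite observable $f$ on $X$, put
$$d_t(f)=\mathbb P(f\circ\pi_0\ne f\circ\pi_t).$$
Up to an error of probability $\varepsilon$, the observable $f$ depends only on $y$ and on finitely many coordinates of $\beta$, say $N$ of them. Then $d_t(f)\le2\varepsilon+Nt$. Hence $d_t(f)\to0$ as $t\to0$.

The pair $(\pi_t,\pi_{t'})$ has the same law as $(\pi_0,\pi_{|t-t'|})$, so
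$$|d_t(f)-d_{t'}(f)|\le d_{|t-t'|}(f).\tag{5.2}$$
In particular $d_t(f)$ is continuous in $t$. Choose $t_0\in(0,1]$ such that $d_t(y_1)\le\delta_1$ for all $t\le t_0$.

**Step 2: passing from one level to the next.** We claim that for every $j$,
$$\sup_{t\le t_0}d_t(y_j)\le\delta_j\quad\Longrightarrow\quad\sup_{t\le t_0}d_t(M_j)\le\delta_{j+1}.\tag{5.3}$$

Suppose not. By continuity there is $t\le t_0$ with
$$d_t(M_j)=\delta_{j+1},\qquad d_t(y_j)\le\delta_j.$$
Write $f'=f\circ\pi_t$ for observables $f$ on $X$, and put
$$z=M_j-M_j',\qquad\zeta=(z,p_j,p_j').$$
The observable $z$ takes values in $\mathbb F_j^6$ and is nonzero with probability $\delta_{j+1}$. By (3.3),
$$H(\zeta)<\theta_j/8.\tag{5.4}$$

Consider the $\langle\zeta\rangle$-measurable random set
$$Q=\{x\in\mathbb F_j:\ \psi_j-\psi_j'+\varphi_j(x,z^{S_j})\ne0\}.$$
Let $\lambda$ be the joint law of $(s_j,Q)$, and let $\lambda_0$ be the product of its marginals. Let $R$ be the event that the first coordinate belongs to the second. We compare $\lambda_0(R)$ with $\lambda(R)$.

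By Lemma 2.1, $z^{S_j}\ne0$ with probability at least $1-\delta_{j+1}\ge3/4$. On this event $|Q|\ge3q_j/4$, by (3.2). Therefore
$$\lambda_0(R)=\theta_j\,\mathbb E|Q|/q_j\ge\tfrac9{16}\theta_j\ge\theta_j/2.$$

On the other hand, suppose that $s_j\ne*$ and $y_j=y_j'$. Then $s_j=s_j'$ and $u_j=u_j'$. By (3.5) and the linearity of $\varphi_j$, this means that $s_j\notin Q$. Thus $s_j\in Q$ forces $y_j\ne y_j'$, and so
$$\lambda(R)\le d_t(y_j)\le\theta_j/8.$$

Apply the standard inequality $D_{\mathrm{KL}}(\lambda\|\lambda_0)\ge\int F\,d\lambda-\log\int \exp(F)\,d\lambda_0$ with $F=-1_R$. It gives
$$\begin{aligned}
I(s_j;\langle\zeta\rangle)\ \ge\ D_{\mathrm{KL}}(\lambda\|\lambda_0)
&\ge-\lambda(R)-\log\bigl(1-(1-e^{-1})\lambda_0(R)\bigr)\\
&\ge-\lambda(R)+\tfrac12\lambda_0(R)\ \ge\ \theta_j/8.
\end{aligned}$$
This contradicts (5.1) and (5.4), and proves (5.3).

**Step 3: conclusion.** Since $M_j$ determines $y_{j+1}$, induction shows that the conclusion of (5.3) holds for every $j$.

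Fix $k$. For all $j\ge n_k$, the observable $M_j$ also determines $b_k$. So $d_t(b_k)\le\delta_{j+1}$ for all such $j$ and all $t\le t_0$. Hence $d_t(b_k)=0$ for $t\le t_0$, and (5.2) gives $d_1(b_k)=0$.

This says that $b_k(\beta,y)=b_k(\beta',y)$ almost surely. By Fubini's theorem, $b_k$ is a function of $y$. ∎

*Proof of Theorem A(3).* Suppose that $X\cong K^\Gamma\times Y$, and let $\mathcal K$ be the $\sigma$-algebra of the Bernoulli factor. By Proposition 5.1, $Y$ extends the Bernoulli shift $\langle b\rangle$, so $Y$ is free. By Lemma 4.1, (F1) and (F2),
$$h\le\operatorname{Rok}_X(\langle b\rangle)+\operatorname{Rok}(X\mid\langle b\rangle)\le\operatorname{Rok}(Y)=\operatorname{Rok}(X\mid\mathcal K).$$
Proposition 4.2 now shows that $\mathcal K$ is trivial. ∎

## 6. Sofic entropy

Fix any sofic approximation $\Sigma=(\sigma_n:\Gamma\to\operatorname{Sym}(V_n))_n$. We use the definitions of [B1, §3], which we recall.

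Let $\mathcal Y$ be a compact metric space. The empirical measure of $x\in\mathcal Y^{V_n}$ is the law of $(x(\sigma_n(g)^{-1}v))_{g\in\Gamma}$ for a uniformly random $v\in V_n$. Let $\Omega(\mathcal O,\sigma_n)$ be the set of $x$ whose empirical measure lies in $\mathcal O$. For an invariant measure $\nu$ on $\mathcal Y^\Gamma$,
$$h_\Sigma(\nu)=\sup_{\eta>0}\ \inf_{\mathcal O\ni\nu}\ \limsup_{n\to\infty}|V_n|^{-1}\log\operatorname{cov}_\eta\Omega(\mathcal O,\sigma_n).$$
Here $\mathcal O$ ranges over weak* neighborhoods of $\nu$, and $\operatorname{cov}_\eta$ is the covering number for the normalized $\ell^1$ metric.

**Proposition 6.1.** *If $Y$ is a factor of $X$ with $\sigma$-algebra $\mathcal F$, then*
$$h_\Sigma(Y)\ge h-\operatorname{Rok}(X\mid\mathcal F).$$

*Proof.* Give $\mathcal Y=\{0,1\}^{\mathbb N}$ the metric $\sum_{i\ge1}2^{-i}|x_i-x_i'|$. Choose a map $f=(f_1,f_2,\dots):X\to\mathcal Y$ that generates $\mathcal F$. Then $Y\cong(\mathcal Y^\Gamma,\nu)$, where $\nu$ is the law of $f^\Gamma$.

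Let $c>\operatorname{Rok}(X\mid\mathcal F)$, and take $\alpha$ from (F5). Fix $k$ and $\varepsilon\in(0,1/4)$. Put $a=(b_0,\dots,b_k)$, and let $N$ be the size of its range. Since $\alpha$ and $f$ generate $X$, there are an integer $l$, a finite nonempty set $T$ and a function $\Phi$ such that
$$\mathbb P\bigl(a\ne\Phi(\alpha^T,(f_1,\dots,f_l)^T)\bigr)<\varepsilon.\tag{6.1}$$
Put $\eta=\varepsilon2^{-l}/|T|$.

Now let $\mathcal O$ be any open neighborhood of $\nu$. By (3.6), for large $m>k$ we can approximate $\alpha$ and $f$ in probability by functions $\tilde\alpha$ and $\tilde f$ of finitely many translates of $\xi_m$. Choose them so that $H(\tilde\alpha)<c$, the law of $\tilde f^\Gamma$ lies in $\mathcal O$, and (6.1) holds with $\tilde\alpha,\tilde f$ in place of $\alpha,f$.

Label $V_n$ by independent copies of $\xi_m$. Apply the local rules $a,\tilde\alpha,\tilde f$ along $\sigma_n$ to obtain random labelings $\mathbf a,\boldsymbol\alpha,\mathbf f$ of $V_n$.

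Their joint empirical measure converges in probability to the law of $(a,\tilde\alpha,\tilde f)^\Gamma$. Indeed, soficity gives convergence of the expected frequency of each finite pattern. The variance of this frequency is $O(|V_n|^{-1})$, because the occurrence of the pattern at one vertex is independent of its occurrence at all but boundedly many others. So, with probability tending to $1$, the following all hold:

- $\mathbf f\in\Omega(\mathcal O,\sigma_n)$;
- the empirical distribution of the symbols of $\boldsymbol\alpha$ has entropy less than $c$;
- applying $\Phi$ along $\sigma_n$ to $(\boldsymbol\alpha,\mathbf f)$ gives $\mathbf a$ at all but $\varepsilon|V_n|$ vertices.

We count the values that $\mathbf a$ takes on this event. Since $\mathbf a$ consists of independent copies of $a$, there are at least $\exp(|V_n|(H(a)-o(1)))$ of them.

For an upper bound, note that there are at most $\exp(|V_n|(c+o(1)))$ possibilities for $\boldsymbol\alpha$. Fix a smallest $\eta$-cover of $\Omega(\mathcal O,\sigma_n)$. Replacing $\mathbf f$ by a nearest point of the cover changes the output of $\Phi$ on a fraction of at most $|T|2^l\eta=\varepsilon$ of the vertices. Thus $\boldsymbol\alpha$ and that point determine $\mathbf a$ up to normalized Hamming distance $2\varepsilon$.

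Comparing the two counts and using the usual bound on the size of a Hamming ball, we obtain
$$\liminf_{n\to\infty}|V_n|^{-1}\log\operatorname{cov}_\eta\Omega(\mathcal O,\sigma_n)\ge H(a)-c-H_2(2\varepsilon)-2\varepsilon\log N.$$
Since $\eta$ does not depend on $\mathcal O$, the right side is a lower bound for $h_\Sigma(Y)$. Let $\varepsilon\to0$, then $k\to\infty$, and then $c\downarrow\operatorname{Rok}(X\mid\mathcal F)$. ∎

Taking $Y=X$ gives $h_\Sigma(X)\ge h$, and (F7) gives equality. For a nontrivial factor $Y$, Propositions 4.2 and 6.1 give $h_\Sigma(Y)>0$. This proves Theorem A(4).

## 7. Sofic homology

We recall the definitions from [B1, §§4 and 7.1]. Consider oriented simplices with vertices in $\Omega(\mathcal O,\sigma_n)$ and diameter less than $\kappa$. Let $Z_d^L(\mathcal O,\kappa,\sigma_n)$ be the group generated by the $d$-cycles that use at most $L$ such simplices. Let $B_d(\mathcal O,\kappa,\sigma_n)$ be the group of boundaries of $(d+1)$-chains of such simplices.

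A measure $\mu$ has *vanishing reduced homology in dimension $d$* if the following holds. For every open $\mathcal O_2\ni\mu$ and $\kappa_2>0$, there are an open set $\mathcal O_1$ with $\mu\in\mathcal O_1\subset\mathcal O_2$ and a number $0<\kappa_1\le\kappa_2$ such that
$$Z_d^L(\mathcal O_1,\kappa_1,\sigma_n)\subset B_d(\mathcal O_2,\kappa_2,\sigma_n)$$
for every $L$ and all large $n$. When $d=0$, this inclusion is required only for cycles with coefficient sum zero, and $\Omega(\mathcal O_1,\sigma_n)$ is required to be nonempty.

We use three results from [B1].

- For totally disconnected alphabets, this property is an isomorphism invariant (Theorem 4.3 and §7.1).
- Bernoulli shifts have this property in every dimension (Proposition 7.1 and Theorem 7.8).
- If a map $\rho$ moves every labeling by less than $\kappa'$ and sends $\Omega(\mathcal O,\sigma_n)$ into itself, then $z-\rho_*z\in B_d(\mathcal O,\kappa+2\kappa',\sigma_n)$ for every $z\in Z^L_d(\mathcal O,\kappa,\sigma_n)$ (Lemma 6.1).

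*Proof of Theorem A(5).* Let $\mathcal X$ be the product of the finite alphabets of $\xi_1,\xi_2,\dots$, with the metric $\sum_j2^{-j}1_{x_j\ne x_j'}$. Represent $X$ by the corresponding measure $\mu$ on $\mathcal X^\Gamma$.

Let $\mathcal X_m$ be the product of the first $m$ alphabets, with the truncated metric. Let $\operatorname{pr}:\mathcal X\to\mathcal X_m$ be the projection, and let $\iota:\mathcal X_m\to\mathcal X$ be the isometric embedding that appends a fixed tail. We apply both maps coordinatewise to labelings. The projected measure $\mu_m$ represents the Bernoulli shift $X_m$, so it has vanishing reduced homology.

Let $d$, $\mathcal O_2$ and $\kappa_2$ be given. Choose $m$ and an open set $\mathcal O_2'\ni\mu_m$ such that $2^{-m}<\kappa_2/4$ and the preimage of $\mathcal O_2'$ lies in $\mathcal O_2$. Apply vanishing for $\mu_m$ to $(\mathcal O_2',\kappa_2/2)$, obtaining $(\mathcal O_1',\kappa_1)$. Let $\mathcal O_1$ be the preimage of $\mathcal O_1'$.

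Let $z\in Z_d^L(\mathcal O_1,\kappa_1,\sigma_n)$, with coefficient sum zero if $d=0$. Then $\operatorname{pr}_*z\in Z_d^L(\mathcal O_1',\kappa_1,\sigma_n)$. For all large $n$, independently of $z$, this cycle lies in $B_d(\mathcal O_2',\kappa_2/2,\sigma_n)$. Hence
$$\iota_*\operatorname{pr}_*z\in B_d(\mathcal O_2,\kappa_2,\sigma_n).$$
The map $\iota\circ\operatorname{pr}$ sends $\Omega(\mathcal O_1,\sigma_n)$ into itself and moves every labeling by less than $\kappa_2/4$. Since $\kappa_1\le\kappa_2/2$, we also have
$$z-\iota_*\operatorname{pr}_*z\in B_d(\mathcal O_2,\kappa_2,\sigma_n).$$
So $z\in B_d(\mathcal O_2,\kappa_2,\sigma_n)$. Finally, when $d=0$, the set $\Omega(\mathcal O_1,\sigma_n)$ contains $\iota\,\Omega(\mathcal O_1',\sigma_n)$, which is nonempty for large $n$. ∎

## References

Numbered statements refer to the arXiv versions.

[A1] T. Austin, *Measure concentration and the weak Pinsker property*, Publ. Math. IHÉS 128 (2018), 1–119.

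[A2] T. Austin, *The geometry of model spaces for probability-preserving actions of sofic groups*, arXiv:1512.01500.

[ABS] T. Austin, L. Bowen and C. Shriver, *Algebraic dynamical systems from LDPC codes satisfy a strong negation of the weak Pinsker property*, arXiv:2312.17387.

[AS] A. Alpeev and B. Seward, *Krieger's finite generator theorem for actions of countable groups III*, Ergodic Theory Dynam. Systems 41 (2021); arXiv:1705.09707.

[B1] L. Bowen, *Sofic homological invariants and the Weak Pinsker Property*, Amer. J. Math. 144 (2022); arXiv:1807.08191.

[B2] L. Bowen, *Measure conjugacy invariants for actions of countable sofic groups*, J. Amer. Math. Soc. 23 (2010).

[B3] L. Bowen, *Zero entropy is generic*, Entropy 18 (2016); arXiv:1603.02621.

[B4] L. Bowen, *Finitary random interlacements and the Gaboriau–Lyons problem*, Geom. Funct. Anal. 29 (2019); arXiv:1707.09573.

[CW] J. L. Carter and M. N. Wegman, *Universal classes of hash functions*, J. Comput. System Sci. 18 (1979).

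[K] H. Kesten, *Full Banach mean values on countable groups*, Math. Scand. 7 (1959).

[KL] D. Kerr and H. Li, *Soficity, amenability, and dynamical entropy*, Amer. J. Math. 135 (2013); arXiv:1008.1429.

[OW] D. Ornstein and B. Weiss, *Entropy and isomorphism theorems for actions of amenable groups*, J. Analyse Math. 48 (1987), 1–141.

[P] S. Popa, *On the superrigidity of malleable actions with spectral gap*, J. Amer. Math. Soc. 21 (2008).

[S1] B. Seward, *Krieger's finite generator theorem for actions of countable groups I*, Invent. Math. 215 (2019).

[S2] B. Seward, *Krieger's finite generator theorem for actions of countable groups II*, J. Mod. Dyn. 15 (2019); arXiv:1501.03367.

[S3] B. Seward, *Weak containment and Rokhlin entropy*, arXiv:1602.06680.

[Sp] D. Spielman, *Linear-time encodable and decodable error-correcting codes*, IEEE Trans. Inform. Theory 42 (1996).
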